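\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tors}{\mathrm{tors}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Torsion homology in $p$-adic congruence towers of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

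\begin{document}
\pagestyle{plain}

\begin{abstract}
Let $M$ be a congruence arithmetic hyperbolic $3$-manifold defined by a quaternion algebra over a number field $F$, and let $p$ be a prime above which this algebra splits. We show that $M$ has an exhausting tower of congruence covers $M_i$ in which the $p$-torsion of $H_1(M_i,\Z)$ has rank at least a constant times $\vol(M_i)^{1-1/(3[F:\Q])}$. For every Bianchi group and every prime $p$, the exponent is $5/6$. We prove the same bound within each non-trivial system of mod $p$ Hecke eigenvalues. For towers at a single place of local degree at least $2$, we deduce that a positive proportion of the mod $p$ cohomology of suitable covers does not lift to characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $M_0\leftarrow M_1\leftarrow\cdots$ be a tower of congruence arithmetic hyperbolic $3$-manifolds which is exhausting, meaning that $\bigcap_i\pi_1(M_i)=\{1\}$. When $M_0$ is closed, a conjecture of Bergeron and Venkatesh \cite{BV} predicts that
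\begin{equation}\label{bvconj}
\lim_{i\to\infty}\frac{\log\#H_1(M_i,\Z)_\tors}{\vol(M_i)}=\frac1{6\pi}.
\end{equation}
Computations of \c{S}eng\"un \cite{Sen} suggest the same behavior for Bianchi groups, and L\^e \cite{Le} proves the upper bound for towers of regular covers. Exponential lower bounds are known when $\Z$ is replaced by a suitable non-trivial local system \cite{BV,Pfaff}. With trivial coefficients, the analytic method is obstructed by small eigenvalues and by regulators, and Bergeron, \c{S}eng\"un, and Venkatesh \cite{BSV} obtain Eq.~(\ref{bvconj}) under unproved hypotheses that control both. Liu \cite{Liu} constructs exhausting towers with exponential torsion by geometric means, but these covers are not known to be congruence covers. To our knowledge, it has been an open problem whether every congruence manifold, or even every Bianchi group, has a congruence tower in which $\log\#H_1(M_i,\Z)_\tors$ grows at least like a positive power of the volume.

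A natural place to look is a $p$-adic analytic tower, say of dimension $d>3$. In such a tower, Calegari and Emerton \cite{CE11,CE09} (see also \cite{BLLS}) prove that
\begin{equation}\label{ce}
\dim H_1(M_i,\F_p)\gg\vol(M_i)^{1-1/d}\quad\text{and}\quad\dim H_1(M_i,\Q)\ll\vol(M_i)^{1-1/d}.
\end{equation}
The rank of the $p$-torsion is the difference of these two dimensions. Since the exponents agree, Eq.~(\ref{ce}) gives no lower bound for it. Our first main result shows that, in the congruence setting, the torsion itself attains this exponent:

\begin{theorem}\label{main}
Let $M$ be a congruence arithmetic hyperbolic $3$-manifold or orbifold, closed or not, defined by a quaternion algebra $B$ over a number field $F$. Let $p$ be any prime such that $B$ splits at all places above $p$. Then there are a constant $c>0$ and an exhausting tower of congruence covers $M\leftarrow M_0\leftarrow M_1\leftarrow\cdots$, with each $M_i\to M_0$ a regular cover of manifolds of $p$-power degree, such that
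\[
\dim_{\F_p}H_1(M_i,\Z)[p]\geq c\cdot\vol(M_i)^{1-\frac{1}{3[F:\Q]}}\qquad\text{for all }i\geq1.
\]
\end{theorem}

For a Bianchi group there is no restriction on $p$, and we obtain
\[
\log\#H_1(M_i,\Z)_\tors\gg\vol(M_i)^{5/6}.
\]
The second main result (Theorem \ref{general}) contains the first. It allows the level to grow at only some of the places above $p$, and it gives the same bound after localizing at any non-trivial maximal ideal of the Hecke algebra that occurs in $H_1$. As applications, we produce congruences between eigenforms and torsion classes (Corollary \ref{eigenforms}), and we find covers on which a positive proportion of the mod $p$ cohomology does not lift (Corollary \ref{nolift}).

The proof uses the character $\Theta$ of the representation of $\prod_{\p\mid p}\SL_2(F_\p)$ on the characteristic zero cohomology of the tower. We show that if there is little torsion, then $\Theta$ is close to a \emph{positive} measure near the identity. Positivity and conjugation invariance then force the mass of the principal congruence subgroup of level $p^n$ to decay like $p^{-nd/3}$. On the other hand, in the absence of torsion, Eq.~(\ref{ce}) says that this mass has order $p^{-n}$. Conjugation by diagonal elements was used to compare the homology of different congruence subgroups by Marshall \cite{Marshall}, in order to prove upper bounds. We need neither analytic torsion nor Galois representations.

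We do not prove Eq.~(\ref{bvconj}), since our exponent is less than $1$. Also, our covers lie within bounded index of principal congruence covers, but we do not show that they can be taken to be principal.

Section \ref{prelim} fixes notation and gives the two estimates of Eq.~(\ref{ce}) in the form that we need. Section \ref{proofs} contains the positivity argument and the proofs of the main results. Section \ref{applications} gives the applications and discusses the limits of the method.

\section{Preliminaries on $p$-adic towers}\label{prelim}

Let $F$ be a number field with exactly one complex place, let $B$ be a quaternion algebra over $F$ that ramifies at every real place, and let $\G$ be the algebraic group of elements of $B$ of reduced norm $1$. Write $\A_f$ for the finite adeles of $F$. A finite volume quotient $\Lambda\backslash\mathbb{H}^3$ is a \emph{congruence} manifold (or orbifold) defined by $B$ if $\Lambda$ contains the image of $\G(F)\cap U$ for some compact open subgroup $U\subset\G(\A_f)$.

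Fix a prime $p$ and a non-empty set $S$ of places of $F$ above $p$ at which $B$ splits. Set
\[
G=\prod_{\p\in S}\SL_2(F_\p),\qquad s=\#S,\qquad d_\p=3[F_\p:\Q_p],\qquad d=\sum_{\p\in S}d_\p.
\]
Let $K_\p(n)$ be the kernel of $\SL_2(\Oo_\p)\to\SL_2(\Oo_\p/p^n)$. For a vector $\bn=(n_\p)_{\p\in S}$ of integers $n_\p\geq2$, put $K(\bn)=\prod_\p K_\p(n_\p)$. We identify an integer with the corresponding constant vector. The group $K=K(2)$ is a uniform pro-$p$ group of dimension $d$. It is torsion-free, and $K(n)=K^{p^{n-2}}$. If $\mu$ is the Haar measure on $G$ with $\mu(K)=1$, then
\begin{equation}\label{haar}
\mu(K(\bn))=\prod_{\p\in S}p^{-d_\p(n_\p-2)}.
\end{equation}

Fix also a compact open subgroup $U^S$ of the finite adelic points of $\G$ away from $S$. For each open subgroup $H\subseteq K$, put $\Gamma_H=\G(F)\cap HU^S$. By strong approximation \cite[\S7.7]{MR}, $\Gamma_H$ is dense in $H$, and
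\[
Y_H:=\G(F)\backslash\big(\mathbb{H}^3\times\G(\A_f)\big)/HU^S=\Gamma_H\backslash\mathbb{H}^3.
\]
This is a connected orientable hyperbolic $3$-manifold of volume $[K:H]\vol(Y_K)$. It is the interior of a compact manifold whose boundary is a (possibly empty) union of tori, so its Euler characteristic is $0$.

\subsection{Hecke operators}\label{hecke}
Choose a finite set of places, containing those above $p$, outside which $B$ splits and $U^S$ is a product of groups $\SL_2(\Oo_\q)$. Let $\T$ be the commutative $\Z_p$-algebra generated by the spherical Hecke operators of $\SL_2(F_\q)$ for $\q$ outside this set. It acts on $H_i(Y_H,\Z_p)$, and on $H_i(Y_H,W)$ for each continuous representation $W$ of $H$ on a finite $\F_p$-vector space. These actions are compatible with long exact sequences, with Shapiro's lemma, and with right translation by $G$. All of these homology groups are finitely generated over $\Z_p$, so their localizations at maximal ideals of $\T$ are direct summands.

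On $H_0(Y_K,\F_p)$ and $H_3(Y_K,\F_p)$, each double coset acts by its degree. We call the corresponding maximal ideal $\m_0$ of $\T$ \emph{trivial}. From now on, the subscript $\m$ has one of two meanings:
\begin{enumerate}[(i)]
\item it is empty, so that no localization is performed; or
\item it denotes localization at a maximal ideal $\m\neq\m_0$ with $H_1(Y_K,\F_p)_\m\neq0$.
\end{enumerate}
In either case, we define
\begin{gather*}
b(H)=\mathrm{rank}_{\Z_p}H_1(Y_H,\Z_p)_\m,\qquad \bar b(H)=\dim_{\F_p}H_1(Y_H,\F_p)_\m,\\
t(H)=\dim_{\F_p}H_1(Y_H,\Z_p)_\m[p].
\end{gather*}
Since $H_1(Y_H,\F_p)=H_1(Y_H,\Z_p)/p$, we have $\bar b(H)=b(H)+t(H)$. If $H'\subseteq H$ is open, then $\F_p[H/H']$ is a successive extension of $[H:H']$ trivial modules, because $H$ is a pro-$p$ group. Shapiro's lemma therefore gives the standard inequality
\begin{equation}\label{monotone}
\bar b(H')\leq[H:H']\cdot\bar b(H).
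\end{equation}

\subsection{Result of Bergeron, Linnell, L\"uck, and Sauer}
The following is \cite[Theorems 1.1 and 1.2]{BLLS}, which extends the upper bound of \cite{CE09}.

\begin{theorem}[Bergeron--Linnell--L\"uck--Sauer, 2014]\label{blls}
Let $X$ be a finite connected CW-complex, and let $\phi:\pi_1(X)\to\mathrm{GL}_k(\Z_p)$ be an injective homomorphism whose image has closure of dimension $D\geq1$. Let $X_n\to X$ be the cover defined by the kernel of $\phi$ modulo $p^n$, and let $\iota_n$ be its degree. Then
\[
\dim H_1(X_n,\Q)=\beta\,\iota_n+O(\iota_n^{1-1/D}),\qquad\dim H_1(X_n,\F_p)=\bar\beta\,\iota_n+O(\iota_n^{1-1/D}),
\]
where $\beta$ is the first $L^2$-Betti number of $X$ and $\bar\beta\geq0$ is a constant.
\end{theorem}

For a hyperbolic $3$-manifold of finite volume we have $\beta=0$ \cite[Theorem 0.1]{LL}. Put
\[
x(\bn)=\mu(K(\bn))\cdot b(K(\bn)).
\]

\begin{corollary}\label{upper}
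\begin{enumerate}[(a)]
\item There is a constant $C_0$ such that $x(n)\leq C_0p^{-n}$ for all $n\geq2$.
\item Fix $n\geq2$ and a non-empty subset $T\subseteq S$. If $n_\p=N$ for $\p\in T$ and $n_\p=n$ for $\p\notin T$, then $x(\bn)\to0$ as $N\to\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
Localization can only decrease $b$. For (b), apply Theorem \ref{blls} to a compact core of $Y_{K(n)}$ and the faithful action of $\Gamma_{K(n)}$ on $\bigoplus_{\p\in T}\Oo_\p^2$. For (a), take $n=2$ and $T=S$ in the same argument and use Eq.~(\ref{haar}).
\end{proof}

\subsection{Growth of mod $p$ homology}
In case (i), the next proposition is due to Calegari and Emerton \cite{CE11}. We include a proof, by an argument of Golod--Shafarevich type, that also covers case (ii).

\begin{proposition}\label{lower}
If $d>3$, then there is a constant $c_0>0$ such that
\[
\mu(K(n))\cdot\bar b(K(n))\geq c_0p^{-n}
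\]
for all sufficiently large $n$.
\end{proposition}

\begin{proof}
Write $\beta_i(W)=\dim H_i(Y_K,W)_\m$ and $\chi(W)=\sum_i(-1)^i\beta_i(W)$. We first check that $\chi(W)=0$ for all $W$. By additivity, $\chi(W)=\chi(\F_p)\dim W$. For $W=\F_p[K/K(n)]$, the universal coefficient theorem shows that $\chi(W)$ is the alternating sum of the ranks of the groups $H_i(Y_{K(n)},\Z_p)_\m$. Its absolute value is thus at most $2+2\dim H_1(Y_{K(n)},\Q)$, which is $o(\dim W)$ by Theorem \ref{blls}. Hence $\chi(\F_p)=0$.

Let $I$ be the augmentation ideal of $\F_p[[K]]$. Since $K$ is uniform, the graded ring $\bigoplus_iI^i/I^{i+1}$ is a polynomial ring on $d$ generators of degree $1$ \cite[Theorem 7.24]{DDMS}. In particular,
\[
h_i:=\dim I^i/I^{i+1}=\binom{i+d-1}{d-1}.
\]
Put $W_i=\F_p[[K]]/I^i$, let $n\geq3$, and set $r=p^{n-2}$. As $g^r-1=(g-1)^r\in I^r$ for $g\in K$, there are exact sequences
\[
0\to J\to\F_p[K/K(n)]\to W_r\to0,\qquad0\to\F_p^{\,h_{r-1}}\to W_r\to W_{r-1}\to0,
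\]
where $J$ is a quotient of $I^r$. The first gives $\bar b(K(n))\geq\beta_1(W_r)-\beta_0(J)$, and the second gives $\beta_2(W_r)\geq\beta_2(\F_p)h_{r-1}-\beta_3(W_{r-1})$. Since $\chi(W_r)=0$, we also have $\beta_1(W_r)\geq\beta_2(W_r)-\beta_3(W_r)$. Therefore
\begin{equation}\label{gs}
\bar b(K(n))\geq\beta_2(\F_p)h_{r-1}-\beta_3(W_{r-1})-\beta_3(W_r)-\beta_0(J).
\end{equation}

In case (ii), $\beta_0$ and $\beta_3$ vanish on $\F_p$, hence on every $W$, and $\beta_2(\F_p)=\beta_1(\F_p)\geq1$. The right side of Eq.~(\ref{gs}) is then at least $h_{r-1}$.

In case (i), we have $\beta_1(\F_p)\geq d$ because $\Gamma_K$ surjects onto $K/K(3)\simeq\F_p^d$. Also, $\beta_0(J)=\dim J/IJ\leq h_r$. If $Y_K$ is not compact, then $\beta_3=0$ and $\beta_2(\F_p)=\beta_1(\F_p)-1$, so the right side is at least $(d-1)h_{r-1}-h_r$. If $Y_K$ is compact, then $\beta_2(\F_p)=\beta_1(\F_p)$, and Poincar\'e duality gives $H_3(Y_K,W_i)\simeq W_i^K$. Since the graded ring is a domain, $W_i^K=I^{i-1}/I^i$. The right side is then at least $(d-1)h_{r-1}-h_{r-2}-h_r$.

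As $h_i\sim i^{d-1}/(d-1)!$ and $d>3$, in all cases $\bar b(K(n))\gg r^{d-1}$ for large $n$. Finally, $\mu(K(n))=r^{-d}$.
\end{proof}

\section{Torsion growth: Proof of main results}\label{proofs}

We first bound the decay of $x(n)$ in terms of the torsion at levels close to the principal ones. We then compare this bound with the estimates of Section \ref{prelim}.

\subsection{The character of the tower}
Consider
\[
V=\varinjlim_H\,\mathrm{Hom}_{\Z_p}\big(H_1(Y_H,\Z_p)_\m,\Q_p\big),
\]
which is the $\m$-part of $\varinjlim_HH^1(Y_H,\Q_p)$. Right translation makes $V$ a smooth representation of $G$. By the transfer, $V^H$ is the term of the limit indexed by $H$, so $\dim V^H=b(H)$. For a locally constant, compactly supported function $f:G\to\Q$, the operator $\int_Gf(g)g\,d\mu(g)$ on $V$ thus has finite rank. We denote its trace by $\Theta(f)$, and we write $\Theta(Z)=\Theta(1_Z)$ for a compact open set $Z$. Since $G$ is unimodular,
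\begin{equation}\label{invariance}
\Theta(\gamma Z\gamma^{-1})=\Theta(Z)\qquad\text{for all }\gamma\in G.
\end{equation}
For an open subgroup $H\subseteq K$, we have $\Theta(H)=\mu(H)b(H)$.

Let $H_0$ be an open normal subgroup of $K$, and let $g\in K$. Then
\[
\Theta(gH_0)=\mu(H_0)\,\mathrm{tr}(g\mid V^{H_0}).
\]
The element $g$ acts on $V^{H_0}$ with $p$-power order. The cyclotomic polynomials $\Phi_{p^i}$ are irreducible over $\Q_p$, so the characteristic polynomial of $g$ is a product of them. It follows that
\begin{equation}\label{rational}
\Theta(g^aH_0)=\Theta(gH_0)\in\Q\qquad\text{whenever }p\nmid a.
\end{equation}
In particular, $\Theta(f)$ is a rational number if $f$ is supported in $K$, and it makes sense to compare such values.

For integers $2\leq n<N$, define
\[
A(n,N)=\prod_{\p\in S}\big(K_\p(n)\smallsetminus K_\p(N)\big).
\]
Expanding the indicator function of this set and applying Corollary \ref{upper}(b), we find that
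\begin{equation}\label{limit}
\lim_{N\to\infty}\Theta(A(n,N))=x(n).
\end{equation}
For $R\geq1$ and $2\leq m<N\leq\infty$, let $\mathcal{H}_R(m,N)$ be the set of subgroups $H$ such that
\[
K(\bn+R)\subseteq H\subseteq K(\bn)
\]
for some $\bn$ with $m\leq n_\p<N$ for all $\p\in S$. The following inequality is the main step.

\begin{proposition}\label{decay}
Let $j\geq1$ and $R=4j+2$. There is a constant $C_1$, depending only on $G$ and $j$, with the following property. Let $m\geq2$, $n=m+2j$, and $n<N<\infty$. If $\varepsilon\geq0$ and
\begin{equation}\label{small}
t(H)\leq\varepsilon\,[K:H]^{1-1/d}\qquad\text{for all }H\in\mathcal{H}_R(m,N),
\end{equation}
then
\[
\Theta(A(n,N))\leq3^sp^{-(2j-1)d/3}\,\Theta(A(m,N))+C_1\varepsilon p^{-n}.
\]
\end{proposition}

The proof rests on two lemmas, in which we keep the notation of the proposition. The set $A(m,N)$ is the disjoint union of the \emph{shells}
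\[
\Sigma(\bn)=\prod_{\p\in S}\big(K_\p(n_\p)\smallsetminus K_\p(n_\p+1)\big),\qquad m\leq n_\p<N.
\]
Call a function $f:G\to\Q$ \emph{regular} if it is supported in $A(m,N)$ and its restriction to each shell $\Sigma(\bn)$ is invariant under right multiplication by $K(\bn+R)$. Call a set regular if its indicator function is regular.

\begin{lemma}\label{positivity}
Assume Eq.~(\ref{small}). If $f$ is regular and $0\leq f\leq1$, then $\Theta(f)\geq-E$, where
\[
E=\varepsilon\,p^{dR+2-m}\prod_{\p\in S}\big(1-p^{-d_\p/d}\big)^{-1}.
\]
\end{lemma}

\begin{proof}
Let $g$ lie in a shell $\Sigma(\bn)$ of $A(m,N)$, and put
\[
H_0=K(\bn+R),\qquad H=\langle g\rangle H_0,\qquad H'=\langle g^p\rangle H_0.
\]
Then $H\in\mathcal{H}_R(m,N)$, and $[H:H']=p$ because $g\notin H_0$. By Eq.~(\ref{monotone}),
\[
\Theta(H')\leq\mu(H')\bar b(H')\leq\mu(H)\bar b(H)=\Theta(H)+\mu(H)t(H).
\]
Together with Eq.~(\ref{small}), this gives
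\[
\Theta(H\smallsetminus H')\geq-\mu(H)t(H)\geq-\varepsilon\mu(H)^{1/d}\geq-\varepsilon\mu(K(\bn))^{1/d}.
\]
The set $H\smallsetminus H'$ is a disjoint union of cosets $g^aH_0$ with $p\nmid a$, and by Eq.~(\ref{rational}), $\Theta$ takes the same value on all of them. Hence
\[
\Theta(gH_0)\geq-\varepsilon\mu(K(\bn))^{1/d}.
\]
The shell $\Sigma(\bn)$ consists of at most $p^{dR}$ cosets of $H_0$, and on each of them $f$ is a constant between $0$ and $1$. Therefore
\[
\Theta(f)\geq-\varepsilon p^{dR}\sum_{\bn}\mu(K(\bn))^{1/d},
\]
where we may extend the sum to all $\bn$ with every $n_\p\geq m$. By Eq.~(\ref{haar}), this sum equals $p^{2-m}\prod_\p(1-p^{-d_\p/d})^{-1}$.
\end{proof}

\begin{lemma}\label{packing}
Put $P=p^{(2j-1)d/3}$. There are a compact open set $Z\subset G$ and $G$-conjugates $Z_1,\dots,Z_{3^s}$ and $Z'_1,\dots,Z'_P$ of $Z$ such that:
\begin{enumerate}[(a)]
\item the union of the $Z_i$ is $A(n,N)$;
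\item the $Z'_i$ are pairwise disjoint subsets of $A(m,N)$;
\item all of the sets $Z_i$ and $Z_i'$ are regular.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking products over $S$, we may assume that $S=\{\p\}$. Let $v$ be the valuation on $F_\p$ with $v(p)=1$. For $g\in G$, let $\delta(g)$ be the least valuation of an entry of $g-1$. Thus $A(n,N)=\{g:n\leq\delta(g)<N\}$, and $\delta$ is invariant under conjugation by $\SL_2(\Oo_\p)$. Define
\[
Z=\left\{h=\begin{pmatrix}a&b\\c&e\end{pmatrix}\in A(n,N)\ :\ v(c)\leq\delta(h)+1\right\}.
\]
For $h\in Z$, the entries of $hk-h=h(k-1)$ have valuation at least $\delta(k)$. Consequently,
\begin{equation}\label{stable}
h\in Z\ \text{ and }\ \delta(k)>\delta(h)+1\quad\Longrightarrow\quad hk\in Z.
\end{equation}
In particular, $Z$ is a finite union of cosets of $K(N+1)$, so it is compact and open.

For (a), let $g=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)\in A(n,N)$. Its conjugates $\kappa g\kappa^{-1}$ by the three matrices
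\[
\kappa=\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad\begin{pmatrix}1&0\\1&1\end{pmatrix}
\]
have lower left entries $c$, $-b$, and $c-b+a-e$. Suppose that none of these conjugates lies in $Z$. Then $b$, $c$, and $a-e$ all have valuation greater than $\delta(g)+1$, and so does $a^2-1=a(a-e)+bc$. Since $v(a-1)\geq2$, we have $v(a+1)=v(2)\leq1$. Hence $v(a-1)>\delta(g)$, and then also $v(e-1)>\delta(g)$. This contradicts the definition of $\delta(g)$. We may thus take the $Z_i$ to be the three sets $\kappa^{-1}Z\kappa$.

For (b), let $y$ run through representatives in $\Oo_\p$ of the $P$ classes modulo $p^{2j-1}$, and put
\[
\gamma_y=\begin{pmatrix}1&y\\0&1\end{pmatrix}\begin{pmatrix}p^j&0\\0&p^{-j}\end{pmatrix}.
\]
For $h=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)\in Z$ and $c'=p^{-2j}c$, we have
\[
g:=\gamma_yh\gamma_y^{-1}=\begin{pmatrix}a+yc'&p^{2j}b+y(e-a)-y^2c'\\c'&e-yc'\end{pmatrix}.
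\]
Here $\delta(h)-2j\leq v(c')\leq\delta(h)+1-2j<\delta(h)$. It follows that $\delta(g)=v(c')$, so $g\in A(m,N)$. Moreover,
\[
\frac{g_{11}-1}{g_{21}}=y+\frac{a-1}{c'}\equiv y\pmod{p^{2j-1}}.
\]
Thus $g$ determines $y$, and we may take the $Z'_i$ to be the sets $\gamma_yZ\gamma_y^{-1}$.

For (c), let $\gamma$ be one of the matrices $\kappa^{-1}$ or $\gamma_y$. Conjugation by $\gamma^{\pm1}$ changes $\delta$ by at most $2j$. Suppose that $h\in Z$, that $g=\gamma h\gamma^{-1}$ lies in the shell $\Sigma(l)$, and that $k\in K(l+R)$. Then $\delta(h)<l+1+2j$, and so
\[
\delta(\gamma^{-1}k\gamma)\geq l+R-2j=l+2j+2>\delta(h)+1.
\]
By Eq.~(\ref{stable}), $gk\in\gamma Z\gamma^{-1}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
By Lemma \ref{packing}, the functions
\[
3^{-s}\Big(\sum_i1_{Z_i}-1_{A(n,N)}\Big)\qquad\text{and}\qquad1_{A(m,N)}-\sum_i1_{Z'_i}
\]
are regular and take values in $[0,1]$. Lemma \ref{positivity} and Eq.~(\ref{invariance}) now give
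\[
\Theta(A(n,N))\leq3^s\big(\Theta(Z)+E\big)\qquad\text{and}\qquad P\cdot\Theta(Z)\leq\Theta(A(m,N))+E.
\]
Therefore $\Theta(A(n,N))\leq3^sP^{-1}\Theta(A(m,N))+2\cdot3^sE$. Since $m=n-2j$, the proposition holds with
\[
C_1=2\cdot3^sp^{dR+2j+2}\prod_{\p\in S}\big(1-p^{-d_\p/d}\big)^{-1}.\qedhere
\]
\end{proof}

\subsection{Congruence subgroups with large torsion}
We can now prove the general form of our result.

\begin{theorem}\label{general}
Assume that $d>3$, and let $\m$ be as in case (i) or (ii) of Section \ref{hecke}. There are $\varepsilon>0$ and $R\geq2$ such that, for every sufficiently large $m$, some $H\in\mathcal{H}_R(m,\infty)$ satisfies
\begin{equation}\label{large}
t(H)>\varepsilon\,[K:H]^{1-1/d}.
\end{equation}
Moreover:
\begin{enumerate}[(a)]
\item there is a chain $H_1\supset H_2\supset\cdots$ of open normal subgroups of $K(R)$, with trivial intersection, all of which satisfy Eq.~(\ref{large});
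\item if $S$ consists of one place, then there is an integer $r$ such that, for every sufficiently large $m$, some $H$ with $K(m+r)\subseteq H\subseteq K(m)$ satisfies Eq.~(\ref{large}).
\end{enumerate}
\end{theorem}

\begin{proof}
Let $C_0$ and $c_0$ be as in Corollary \ref{upper} and Proposition \ref{lower}. Choose $j\geq1$ so that $3^sC_0p^{2-2j}\leq c_0/4$. Let $R$ and $C_1$ be as in Proposition \ref{decay}, and choose $\varepsilon>0$ so that $(C_1+p^2)\varepsilon\leq c_0/4$.

Let $m$ be large, and put $n=m+2j$. Since $3$ divides $d$, we have $d\geq6$, and hence
\begin{equation}\label{choice}
3^sp^{-(2j-1)d/3}x(m)\leq3^sC_0p^{2-2j}p^{-n}\leq\tfrac14c_0p^{-n}.
\end{equation}
Suppose that no $H\in\mathcal{H}_R(m,\infty)$ satisfies Eq.~(\ref{large}). Applying this to $H=K(n)$ and using Proposition \ref{lower}, we get
\begin{equation}\label{xlower}
x(n)=\mu(K(n))\big(\bar b(K(n))-t(K(n))\big)\geq(c_0-p^2\varepsilon)p^{-n}.
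\end{equation}
On the other hand, Proposition \ref{decay} applies for every $N>n$. Letting $N\to\infty$ and using Eqs.~(\ref{limit}) and (\ref{choice}), we get
\[
x(n)\leq\big(\tfrac14c_0+C_1\varepsilon\big)p^{-n}.
\]
Together these give $c_0\leq c_0/2$, a contradiction. This proves the first assertion.

For (a), note that the commutator of an element of $K(R)$ with an element of $K(\bn)$ lies in $K(\bn+R)$. So for $m\geq R$, each member of $\mathcal{H}_R(m,\infty)$ is a normal subgroup of $K(R)$ contained in $K(m)$. Having found $H_i$, we obtain $H_{i+1}$ by applying the first assertion with $m>i$ so large that $K(m)\subsetneq H_i$.

For (b), choose $r_0\geq1$ with $C_0p^{-r_0}\leq c_0/4$, and take $N=n+r_0$. Suppose that no $H\in\mathcal{H}_R(m,N)$ satisfies Eq.~(\ref{large}). Then Eq.~(\ref{xlower}) still holds. Since $s=1$, we have $\Theta(A(n,N))=x(n)-x(N)$ and $\Theta(A(m,N))\leq x(m)$. Proposition \ref{decay} and Eq.~(\ref{choice}) then yield
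\[
x(n)\leq x(N)+\big(\tfrac14c_0+C_1\varepsilon\big)p^{-n}\leq\big(\tfrac12c_0+C_1\varepsilon\big)p^{-n}.
\]
This gives $c_0\leq3c_0/4$, again a contradiction. Hence (b) holds with $r=2j+r_0+R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $M=\Lambda\backslash\mathbb{H}^3$, where $\Lambda$ contains the image of $\G(F)\cap U$. Let $S$ be the set of all places above $p$. Then $d=3[F:\Q]\geq6$, because $F$ has a complex place. Choose $U^S$ and $n_0\geq2$ with $K(n_0)U^S\subseteq U$, and apply Theorem \ref{general}(a) in case (i). After increasing $n_0$ and discarding finitely many $H_i$, we may assume that $H_1\subseteq K(n_0)\subseteq K(R)$. Set $M_0=Y_{K(n_0)}$ and $M_i=Y_{H_i}$ for $i\geq 1$. The tower is exhausting because $\Gamma_K$ injects into $K$, and $M_i\to M_0$ is regular with group $K(n_0)/H_i$. Since $\vol(M_i)=[K:H_i]\vol(Y_K)$ and $t(H_i)=\dim_{\F_p}H_1(M_i,\Z)[p]$, the bound follows from Eq.~(\ref{large}).
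\end{proof}

\section{Applications and examples}\label{applications}

\subsection{Bianchi groups}
Taking $B=M_2(F)$ in Theorem \ref{main} gives the following.

\begin{corollary}
Let $F$ be any imaginary quadratic field, and let $p$ be any prime. There is a chain $\Gamma_1\supset\Gamma_2\supset\cdots$ of torsion-free congruence subgroups of $\SL_2(\Oo_F)$ of $p$-power level, with trivial intersection, such that
\[
\dim_{\F_p}\Gamma_i^{\mathrm{ab}}[p]\gg[\SL_2(\Oo_F):\Gamma_i]^{5/6}.
\]
\end{corollary}

\begin{proof}
In the proof of Theorem \ref{main}, take $U^S=\prod_{\q\nmid p}\SL_2(\Oo_\q)$.
\end{proof}

If $p$ is inert or ramified in $F$, then Theorem \ref{general}(b) shows that subgroups satisfying this bound occur at every scale: for each large $m$, there is one between the principal congruence subgroups of levels $p^{m+r}$ and $p^m$.

\subsection{Congruences between eigenforms and torsion classes}
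We return to the setting of Section \ref{prelim}, with $d>3$.

\begin{corollary}\label{eigenforms}
Let $\lambda$ be a system of eigenvalues of $\T$ that occurs in $H_1(Y_H,\overline{\Q}_p)$ for some $H$, and suppose that the maximal ideal $\m$ defined by its reduction is non-trivial. Then there is a chain of open subgroups $H_i\subseteq K$, with trivial intersection, such that
\[
\dim_{\F_p}H_1(Y_{H_i},\Z_p)_\m[p]\gg\vol(Y_{H_i})^{1-1/d}.
\]
In particular, $\lambda$ is congruent to the eigenvalues of a torsion class of the same level away from $S$.
\end{corollary}

\begin{proof}
By assumption, $H_1(Y_H,\F_p)_\m\neq0$. The proof of Eq.~(\ref{monotone}) applies to any maximal ideal, so $H_1(Y_K,\F_p)_\m\neq0$. Now apply Theorem \ref{general}(a) in case (ii).
\end{proof}

For example, consider a weight $2$ Bianchi newform with trivial central character and eigenvalues $a_\q$. If $\varpi$ is a uniformizer at $\q$, then the double coset of $\mathrm{diag}(\varpi,\varpi^{-1})$ has eigenvalue $a_\q^2-N\q-1$ and degree $(N\q)^2+N\q$. So $\m$ is non-trivial as soon as $a_\q\not\equiv\pm(1+N\q)$ for one of the primes $\q$ used to define $\T$.

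\subsection{Classes that do not lift to characteristic zero}
In this subsection we do not localize. The image of $H^1(Y_H,\Z)\to H^1(Y_H,\F_p)$ then has codimension $t(H)$ in a space of dimension $\bar b(H)$.

\begin{corollary}\label{nolift}
Suppose that $S=\{\p\}$ with $F_\p\neq\Q_p$. There are $c>0$ and $r\geq0$ such that, for every sufficiently large $m$, some $H$ with $K(m+r)\subseteq H\subseteq K(m)$ satisfies
\[
t(H)\geq c\cdot\bar b(H)\qquad\text{and}\qquad t(H)\geq c\,[K:H]^{1-1/d}.
\]
\end{corollary}

\begin{proof}
By Theorem \ref{blls}, we have $\bar b(K(m))=\bar\beta\,[K:K(m)]+O(p^{(d-1)m})$ and $b(K(m))=O(p^{(d-1)m})$. If $\bar\beta>0$, then $H=K(m)$ has both properties. If $\bar\beta=0$, take $H$ as in Theorem \ref{general}(b). By Eq.~(\ref{monotone}),
\[
\bar b(H)\leq p^{dr}\,\bar b(K(m))\ll p^{(d-1)m}\ll t(H).\qedhere
\]
\end{proof}

\begin{remark}
This proof also shows in what sense the exponent is sharp. If $\bar\beta>0$, then the $p$-torsion already grows exponentially in the principal congruence tower. If $\bar\beta=0$, then $t(H)\ll[K:H]^{1-1/d}$ for all $H$ between $K(m+r)$ and $K(m)$, so Theorem \ref{general}(b) gives the exact order of growth of the largest $p$-rank among these subgroups.
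\end{remark}

\begin{remark}
The hypothesis $d>3$ excludes only the case $G=\SL_2(\Q_p)$, and it is used both in Proposition \ref{lower} and in Eq.~(\ref{choice}). In congruence towers of dimension $3$, the mod $p$ homology can in fact stay bounded. By work of Boston and Ellenberg \cite{BE}, this happens in the tower of Calegari and Dunfield \cite{CD}, whose level grows at a place where $B$ ramifies.
\end{remark}

\end{document}
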